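# Solitons of every knot and link type in the Faddeev model with a generic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study static solutions of the Faddeev model on $\mathbb R^{1+3}$ with a potential $V(\mathbf n_3)$. For a generic potential near the standard mass term, which may be arbitrarily small, we prove that every knot or link type is the position curve of a smooth, exponentially localized solution. A single potential serves for all link types. The solutions are closed braids of twisted strings, held in equilibrium by forces concentrated at the crossings.

## 1. Introduction

The Faddeev model [7] describes maps $\mathbf n:\mathbb R^{1+3}\to\mathbb S^2$. With a potential, its Lagrangian density is
$$-\partial_\alpha\mathbf n\cdot\partial^\alpha\mathbf n-\tfrac12(\partial_\alpha\mathbf n\wedge\partial_\beta\mathbf n)\cdot(\partial^\alpha\mathbf n\wedge\partial^\beta\mathbf n)-V(\mathbf n_3).$$
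Static solutions are the critical points of
$$E(\mathbf n)=\int_{\mathbb R^3}|\nabla\mathbf n|^2+\sum_{i<j}|\partial_i\mathbf n\wedge\partial_j\mathbf n|^2+V(\mathbf n_3).\tag{1.1}$$
They tend to the vacuum $\mathbf e=(0,0,1)$ at infinity, and $\mathbf n^{-1}(-\mathbf e)$ is called the *position curve*. The original model has $V=0$. The standard massive model [9] has $V=V_m:=2m^2(1-\mathbf n_3)$.

Faddeev and Niemi [8] proposed that the model has knotted solitons, in the spirit of Kelvin's vortex atoms. Battye and Sutcliffe [2] found a trefoil numerically. Sutcliffe [20] found further torus knots and asked whether other knots occur. Jennings [11] then found cable and hyperbolic knots. For computations with potentials, see [9, 12].

The rigorous results are of a different kind. Lin and Yang [15] obtained finite-energy minimizers for infinitely many Hopf invariants, with no information on their knot type. Wang and Zhang [22] recently determined the charge-one minimizers on small three-spheres. For the evolution, Lei, Lin and Zhou [13] proved global existence for small data, and Luo, Wang and Wei [16] for short pulses. These solutions have Hopf invariant zero. To our knowledge, no smooth finite-energy static solution on $\mathbb R^3$ with a knotted position curve has been constructed, for any potential.

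We show that every knot and link occurs. Enciso and Peralta-Salas [6] proved an analogous statement for steady Euler flows, using solutions of a linear equation with infinite energy.

### 1.1. Main results

Let $\mathcal V=\{V\in C^\infty[-1,1]:V(1)=0,\ V'(1)<0\}$, with the $C^\infty$ topology.

**Theorem 1.1.** *There are an open set $\mathcal U\subset\mathcal V$ containing $V_m$ for every $m>0$, and a residual subset $\mathcal G\subset\mathcal U$, with the following property. Let $V\in\mathcal G$, and let $\Gamma\subset\mathbb R^3$ be any knot or link. Then (1.1) has infinitely many smooth critical points $\mathbf n$, converging exponentially to $\mathbf e$, such that $-\mathbf e$ is a regular value and $\mathbf n^{-1}(-\mathbf e)$ is isotopic to $\Gamma$.*

*More precisely, there are integers $N,J_0$ such that any $J_0$ consecutive large integers contain a $Q$ for which there is such a solution with Hopf invariant of modulus $NQ+O(1)$.*

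**Remark 1.2.** The set $\mathcal G$ is dense in $\mathcal U$, so it contains arbitrarily small nonnegative potentials. It is defined by the explicit spectral condition (S) of Section 2.3. We have not verified (S) for $V_m$ itself, and the case $V=0$ is not covered. We do not claim that the solutions are stable.

**Remark 1.3.** Lorentz boosts of these solutions are global smooth solutions of the evolutionary model. They have arbitrarily large energy and keep a prescribed knot type for all time.

### 1.2. Strategy of the proof

#### 1.2.1. A braid held together at its crossings

The building block is a straight twisted string whose tension vanishes. The picture of solitons as twisted rods comes from [8, 10]. We wind $N$ strings around a circle of large radius $R$. Since the tension vanishes, their shape obeys a third-order system coming from the writhe.

Strands interact only near crossings, at distance of order $\log R$. The force there can have either sign, depending on their relative phase. One planar equilibrium can therefore be lifted to space with *any* choice of over- and undercrossings. By an idea of Manturov [18], diagrams of torus links suffice to produce all links.

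#### 1.2.2. Resonances

The linearized operator of the string may have a kernel at nonzero wave numbers. Such modes can resonate on a long closed curve, as in other problems of concentration on curves [5, 17]. We use a conserved Wronskian to show that only boundedly many of any fixed number of consecutive twists $Q$ are resonant. This is the only step that uses (S).

### 1.3. Arrangement of the paper

Section 2 constructs the string and proves that (S) is generic. Section 3 reduces the equation to a system on the strands, which is solved in Section 4. Section 5 inverts the linearized operator and completes the proof.

## 2. Preliminaries

### 2.1. Notations

We write $\mathsf R_\phi$ for the rotation of $\mathbb S^2$ about $\mathbf e$, and $P_u$ for the projection onto $T_u\mathbb S^2$. We put $m^2=-V'(1)/2$. The Hessian of a functional is the quadratic term of its Taylor expansion.

The static equation is strongly elliptic, since the quartic term is convex along rank-one directions. We use Gårding's inequality, elliptic regularity and Agmon's exponentially weighted estimates freely. The notation $X\prec Y$ means that $X\le C_\delta R^\delta Y$ for every $\delta>0$.

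### 2.2. The twisted string

The map $\mathsf R_{kx_3}v(x_1,x_2)$ is a static solution if $v$ is critical for
$$\mathcal E_k(v)=\int_{\mathbb R^2}|\nabla v|^2+|\partial_1v\wedge\partial_2v|^2+k^2(1-v_3^2+|\nabla v_3|^2)+V(v_3).$$
We call $v=(e^{i\vartheta}\sin f(r),\cos f(r))$ *radial*.

**Definition 2.1.** A *string* is a number $k>0$ together with a smooth radial critical point $v$ of $\mathcal E_k$ of finite energy, with $f(0)=\pi$, $f'(0)<0$, $0<f<\pi$ for $r>0$, and $f(\infty)=0$, such that:

(a) the Hessian is nonnegative, and its kernel is spanned by $\partial_1v$, $\partial_2v$, $\mathbf e\times v$;

(b) the energies $g(\tilde k)=\mathcal E_{\tilde k}(v_{\tilde k})$ of the nearby radial critical points satisfy $M:=g'(k)=g(k)/k$ and $K:=g''(k)>0$.

The tension of the string is $g-kg'$, so (b) says that it vanishes nondegenerately. With $\mu^2=k^2+m^2$, the profile equation gives
$$f=A_0K_1(\mu r)+O(e^{-3\mu r}),\qquad A_0>0.\tag{2.1}$$
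Let $\mathcal U$ be the set of potentials that admit a string. By the implicit function theorem $\mathcal U$ is open, and strings depend smoothly on $V$.

**Lemma 2.2.** *$V_m\in\mathcal U$ for every $m>0$.*

Related stability results for planar magnetic skyrmions can be found in [14].

*Proof.* Put $S=\sin f$, $C=\cos f$, $j=S^2/r^2$, $\kappa=k^2S^2$ and $\nu^2=r^{-2}+k^2$.

**Step 1. Existence.** We minimize
$$I=\frac{\mathcal E_k}{2\pi k}=\frac1k\int_0^\infty\big[(1+j+\kappa)f'^2+j+\kappa+V\big]r\,dr$$
over $k>0$ and profiles with $f(0)=\pi$, $f(\infty)=0$. After folding, $0\le f\le\pi$. We have
$$I\ge\frac4k,\qquad I\ge\int_0^\infty\Big(kr+\frac1{kr}\Big)S^2(1+f'^2)\,dr.$$
The first bound keeps $k$ away from $0$. The second bounds $C'$ in $L^2$, so $|C|\le\frac12$ on an interval of definite length, and hence $k$ is bounded. It also makes the variation of $f-SC$ uniformly small near $r=0$ and $r=\infty$.

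Thus a minimizer exists. It satisfies $0<f<\pi$ and
$$\big(r(1+j+\kappa)f'\big)'=rS\big[\nu^2C(1+f'^2)+m^2\big].$$

**Step 2. Monotonicity.** The undifferentiated part $F(r,C)=\nu^2(1-C^2)+2m^2(1-C)$ satisfies
$$F(r,C_1)-F(r,C_2)=(C_2-C_1)\big((C_1+C_2)\nu^2+2m^2\big).$$
Let $\bar C(r)=\max_{[0,r]}C$. Suppose that $C<\bar C$ and $(C+\bar C)\nu^2+2m^2\le0$ at some $r_1$. Since $\nu$ decreases, replacing $C$ by $\min(C,C(r_1))$ on $[0,r_1]$ would lower $I$. Hence $F(r,\bar C)\le F(r,C)$ everywhere. Comparison with $\bar C$ now gives $C=\bar C$.

Therefore $\zeta=-rf'/S\ge0$. The profile equation becomes
$$(1+j+\kappa)r\zeta'=2j\zeta+C\big[(1+2j+2\kappa)\zeta^2-1-k^2r^2\big]-m^2r^2.\tag{2.2}$$

**Step 3. The origin.** For small $r$, (2.2) reads
$$r\zeta'=\frac{1+\zeta+2j\zeta}{1+j+\kappa}\Big(1-\zeta+O\big((S^2+r^2)(1+\zeta)\big)\Big),$$
and the prefactor is at least $\zeta/2$. Suppose that $|\zeta-1|$ exceeds a large multiple of $S^2+r^2$ at a small radius. Integrating backwards, either $\zeta$ blows up at a positive radius, or $\zeta\lesssim r^c$. The latter contradicts $S\to0$.

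So $\zeta=1+O(S^2+r^2)$. It follows that $S/r$ has a positive limit, that $\zeta=1+O(r^2)$, and that $r\zeta'=O(r^2)$. Thus $v\in C^{1,1}$, and $v$ is smooth by elliptic regularity.

**Step 4. Two signs.** Define
$$J=-Sf'/r,\qquad Y=(1+\kappa)f'^2-j,\qquad \Pi=Y+J^2-\kappa-V.$$
We claim that $Y\ge0$, that is, $\zeta\ge\beta:=(1+\kappa)^{-1/2}$. By (2.2),
$$(1+j+\kappa)r(\zeta-\beta)'=r^2\Theta+b\,(\zeta-\beta),\qquad \Theta=\frac{h(C)}{r^4}-k^2C-m^2.\tag{2.3}$$
Here $b$ is continuous, $b(0)<0$, and $h=S^2(2\beta+C\beta^2+C\beta^4)\ge0$. Differentiating $h$ in $C$ gives
$$4h-\beta S^2h'=S^2\beta\big[8+6C\beta(1+\beta^2)+4C^2\beta^6-(1-C^2)(\beta^2+\beta^4)\big].$$
For fixed $\beta\in(0,1]$ the bracket increases with $C\in[-1,1]$. At $C=-1$ it is at least $4(1-\beta^3)^2$, because $6\beta\le4+2\beta^3$. Since $rC'=\zeta S^2$, the function $\Theta$ is nonincreasing in $r$ wherever $\zeta<\beta$.

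Consider a maximal interval on which $\zeta<\beta$. Applying an integrating factor to (2.3), we see that $\Theta<0$ arbitrarily near its left endpoint, even if that endpoint is $0$. Hence $\Theta<0$ throughout, and the interval is unbounded. Then $\zeta<1$ for large $r$, so $S\gtrsim1/r$. This contradicts $I<\infty$.

Thus $Y\ge0$ and $f'<0$. The same contradiction shows $Y\not\equiv0$, so $Y>0$ almost everywhere by analyticity. The profile equation gives $r\Pi'=-2Y$. Since $r\Pi$ is integrable, $\Pi\ge0$.

**Step 5. The Hessian.** Variations with compact support in $\mathbb R^2\setminus\{0\}$ are dense in $H^1$. Each is generated by a deformation $v\circ(\mathrm{id}+sX)^{-1}$. Put
$$p_1=\partial_rX_r,\quad p_2=\frac{X_r+\partial_\vartheta X_\vartheta}r,\quad p_3=\partial_rX_\vartheta,\quad p_4=\frac{\partial_\vartheta X_r-X_\vartheta}r.$$
Changing variables in $\mathcal E_k$, the Hessian is
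$$\int j\big[(p_1-p_2)^2+(p_3+p_4)^2\big]+J^2(p_1+p_2)^2+Y(p_1^2+p_4^2)-\Pi\det\nabla X .$$
Integrating the last term by parts with $r\Pi'=-2Y$, we obtain
$$\int j\big[(p_1-p_2)^2+(p_3+p_4)^2\big]+J^2(p_1+p_2)^2+Y\Big[p_1^2+\frac{(\partial_\vartheta X_r)^2-X_r^2}{r^2}\Big].$$
This is nonnegative when $X_r$ has zero angular mean. By Fatou's lemma, the only null vectors of this kind in $H^1$ are the translations and the rotation.

For $X=X_r(r)e_r$ we also vary $k$, to $ke^{st}$. Put $u=p_1-p_2$ and $w=p_1+p_2$. Using $\int(\Pi p_1p_2-Yp_2^2)=0$, the joint Hessian of $\mathcal E_k/k$ is
$$\frac1{2k}\int f'^2(u+t)^2+(j+\kappa f'^2)(u-t)^2+\Pi u^2+(J^2+\kappa)(w+t)^2+V(w-t)^2.$$
This is positive definite, which proves (a) and $K>0$. Minimality in $k$ gives $g=kg'$. ∎

### 2.3. The spectral condition

Linearize at $\mathsf R_{kx_3}v$ on perturbations $\mathsf R_{kx_3}\varphi(x_1,x_2)e^{i\xi x_3}$. This gives a quadratic family $L(\xi)$ of elliptic operators on $\mathbb R^2$. They are self-adjoint for real $\xi$, Fredholm near the real axis, and positive for large real $\xi$. By analytic Fredholm theory, the set $\Xi$ of real $\xi$ with $\ker L(\xi)\neq0$ is finite. On bounded real intervals,
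$$\|L(\xi)^{-1}\|\lesssim\operatorname{dist}(\xi,\Xi)^{-C_0}.\tag{2.4}$$

**Condition (S).** *For every $\xi\in\Xi\setminus\{0\}$, the ratio $\xi/k$ is irrational and $L'(\xi)$ is definite on $\ker L(\xi)$.*

Let $\mathcal G$ be the set of potentials admitting a string that satisfies (S).

**Lemma 2.3.** *Let $\xi>0$ and $0\ne\varphi\in\ker L(\xi)$. There is a variation of $V$ for which $\delta k=0$ and $\langle\delta L\,\varphi,\varphi\rangle\ne0$.*

*Proof.* Vary the profile by $\delta f=fw$, where $w$ has compact support in the region of large $r$. Keep $k$ fixed, and define the varied potential by the profile equation and $V(1)=0$. The function $\mathsf m(r)=-V'(\cos f)/2$ then varies by
$$\delta\mathsf m=\frac{(rf^2w')'}{rf^2}+O(f^2)(w,w',w'').$$

Scaling gives $\int(\kappa+V)=\int J^2$. The tension therefore equals $\int(f'^2+j+2J^2-2\kappa-\kappa f'^2)$. Its variation is $\int wD_1\,r\,dr$, where $D_1\sim cf^2$ with $c\ne0$. If this integral vanishes, then $\delta k=0$, because $K\neq0$.

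Let $\varphi_f$ be the component of $\varphi$ along the meridians of $\mathbb S^2$, and let $l=-f'/S$. The potential contributes $\mathsf m\,C|\varphi|^2-\mathsf m'|\varphi_f|^2/l$ to the Hessian. Hence $\langle\delta L\,\varphi,\varphi\rangle=\int wD_2\,r\,dr$, where
$$D_2=\frac1r\big(rf^2(H/f^2)'\big)'+O(f^2|\varphi|^2),\qquad H=\oint\Big(|\varphi|^2+\frac1r\Big(\frac{r|\varphi_f|^2}{l}\Big)'\Big)d\vartheta .$$
The error term includes derivatives of $\varphi$, which have the same decay.

The function $\varphi$ has finitely many angular modes. Each solves an exponentially small perturbation of two modified Bessel equations, with distinct masses $\mu_\pm=((k\pm\xi)^2+m^2)^{1/2}$. By Levinson's theorem [4, Ch. 3], one of the two circular components dominates. So $\oint|\varphi|^2\sim cr^{-1}e^{-2\mu_*r}$ for some $\mu_*\in\{\mu_\pm\}$, and $\oint|\varphi_f|^2$ is half of this up to an exponentially small relative error.

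Since $l=\mu+\frac1{2r}+O(r^{-2})$, we find
$$D_2\sim c'r^{-1}e^{-2\mu_*r}\quad(\mu_*\ne\mu),\qquad D_2\sim c'r^{-3}e^{-2\mu r}\quad(\mu_*=\mu),$$
with $c'\ne0$. In neither case is $D_2$ a multiple of $D_1$, so a suitable $w$ exists. ∎

**Proposition 2.4.** *$\mathcal G$ is residual in $\mathcal U$.*

*Proof.* We work locally in $V$, with the roots in a compact interval of $(0,\infty)$. Negative roots are their reflections. Definiteness at these roots is an open condition. So is the avoidance of a given rational value of $\xi/k$. By Baire's theorem it suffices to prove that each condition is dense.

Near each root, a finite-dimensional reduction identifies the roots with the zeros of a real polynomial depending smoothly on $V$. First perturb $V$ so that the number of distinct complex zeros is locally maximal. The roots then depend smoothly on $V$, and the real ones stay real. Perturb again so that the dimensions of their kernels are locally minimal, and hence locally constant.

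Differentiating $L(\xi)\varphi=0$ now gives
$$\langle\delta L\,\varphi,\varphi\rangle=-\delta\xi\,\langle L'(\xi)\varphi,\varphi\rangle .$$
By Lemma 2.3, $L'(\xi)$ has no nonzero isotropic vector in the kernel, so it is definite there. Moreover, $\xi/k$ has nonzero differential. ∎

From now on, we fix $V\in\mathcal G$ and a string satisfying (S).

## 3. Reduction to a system on the strands

Let $Q$ be a large integer, $R=Q/k$ and $\varepsilon=1/R$. We use the coordinates $((R+\eta_1)e^{i\theta},\eta_2)$ and write $\mathbf n=\mathsf R_{Q\theta}u(\eta,\theta)$. Then $E=R\iint\mathfrak e(u)\,d\eta\,d\theta$, where
$$\mathfrak e=\varrho\big(|\nabla u|^2+|\partial_1u\wedge\partial_2u|^2+V\big)+\varrho^{-1}\big(|\mathsf Du|^2+|\nabla u\wedge\mathsf Du|^2\big),\tag{3.1}$$
with $\varrho=1+\varepsilon\eta_1$ and $\mathsf Du=k\,\mathbf e\times u+\varepsilon\partial_\theta u$. This makes sense for every real $R$.

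Put $\Lambda=\exp\sqrt{\log R}$. We cut $\varrho$ off to $1$ outside $|\eta|\le\Lambda$ and regard (3.1) as a density on $\mathbb R^2\times\mathbb S^1$. Let $\mathcal F(u)$ be half its $L^2$ gradient. Brackets denote the inner product of $L^2(d\eta)$.

The strands are described by $a=(z_j,\phi_j)_{j=1}^N$, where $z_j=(x_j,y_j)$. These are functions of $\theta$ which are permuted under $\theta\mapsto\theta+2\pi$. Equivalently, they are functions on a compact one-manifold $\mathcal S$ covering $\mathbb S^1$.

Fix a small $\gamma>0$, to be specified in Section 5. Put $d=3\mu^{-1}\log R$ and $a^{[i]}=(R^\gamma\varepsilon\partial_\theta)^ia$. We call $a$ *admissible* if
$$|z_j|<\Lambda/4,\qquad |z_i-z_j|>(1-\gamma/100)d\quad(i\ne j),\qquad |a^{[i]}|<1\quad(1\le i\le i_0),$$
where $i_0$ is large and fixed.

A *local functional* is a smooth function of $\log R,a,a^{[1]},\dots,a^{[i_0]}$ whose derivatives are all $\prec1$. Functions of $\eta$ are measured in Sobolev norms with weight $e^{\mu'\operatorname{dist}(\eta,\{z_j\})}$, where $\mu'<\mu$ is close to $\mu$.

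We use two elementary facts. Applying $\varepsilon\partial_\theta$ to a local functional gains a factor $R^{-\gamma}$. If a local functional is $\prec R^{-\beta}$, then so are all its derivatives, by interpolation on a slightly smaller admissible set.

### 3.1. The interaction

Let $\oplus$ denote addition in the stereographic coordinate $(u_1+iu_2)/(1+u_3)$. Define
$$U^0(a)=\bigoplus_j\mathsf R_{\phi_j}v(\cdot-z_j),\qquad Z_\alpha=\partial U^0/\partial a_\alpha .$$
The following law is familiar for baby Skyrmions [19].

**Lemma 3.1.** *$\mathcal E_k(U^0)=Ng(k)+W(a)+O(R^{-5})$, where*
$$W=c_0\sum_{i<j}\cos(\phi_i-\phi_j)K_0(\mu|z_i-z_j|),\qquad c_0=4\pi A_0^2\mu^2 .$$

*Proof.* Let $v_j$ be the summands, and $\pi_j$ their horizontal components. Put $B(\pi,\pi')=\int\nabla\pi\cdot\nabla\pi'+\mu^2\pi\cdot\pi'$.

Expand the energy density about the nearest summand. Up to terms containing four factors that decay from at least two different centres, with no centre occurring three times,
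$$\mathcal E_k(U^0)-Ng=\sum_{i\ne j}\Big(B(\pi_i,\pi_j)+\big[d\mathcal E_k(v_j)\chi_{ij}-2B(\pi_j,\pi_i)\big]\Big).$$
Here $\chi_{ij}$ is the variation of $v_j$ produced by adding $\pi_i/2$ to its stereographic coordinate. The omitted terms are $O(R^{-5})$, and $d\mathcal E_k(v_j)=0$. Each unordered pair therefore contributes $-2B(\pi_i,\pi_j)$.

By (2.1), $\rho=(\mu^2-\Delta)\pi$ is $O(e^{-3\mu r})$ and has angular mode one. If $\Delta w=\mu^2w$, the mean value property gives $\int\rho\cdot w=2\pi A_0\operatorname{div}w(0)$. Apply this, on a disc of radius $|z_i-z_j|/2$, to the linear tail of the other summand. We obtain
$$B(\pi_i,\pi_j)=-2\pi A_0^2\mu^2\cos(\phi_i-\phi_j)K_0(\mu|z_i-z_j|)+O(R^{-5}).\qquad∎$$

### 3.2. Formal solutions

**Proposition 3.2.** *There are local functionals $U(a)$ and $c_\alpha(a)$, with $U-U^0\prec R^{-\gamma}$, such that*
$$\langle U-U^0,Z_\alpha\rangle=0,\qquad \mathcal F(U)=\sum_\alpha c_\alpha P_UZ_\alpha+O(R^{-200}).\tag{3.2}$$

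*Proof.* By Definition 2.1(a) and a partition of unity, the Hessian of $\mathcal E_k$ at $U^0$ is uniformly coercive on the orthogonal complement of the $Z_\alpha$. Its inverse there is bounded in our weighted norms, by Agmon's estimate.

Write $U=h+\sqrt{1-|h|^2}\,U^0$, with $h$ tangent to $U^0$ and orthogonal to the $Z_\alpha$. Starting from $h=0$, apply this inverse to the residual, separately at each $\theta$, and subtract the result from $h$.

The initial residual is $\prec R^{-\gamma}$. The true linearization differs from the two-dimensional Hessian by terms with coefficients $\prec R^{-\gamma}$ and by terms containing $\varepsilon\partial_\theta$. Each step thus gains $R^{-\gamma+o(1)}$, and finitely many steps suffice. ∎

Differentiating the first identity in (3.2) gives
$$\langle dU[b],Z_\alpha\rangle=(Gb)_\alpha .$$
The matrix $G(a)$ involves no derivatives of $b$. It is close to the Gram matrix of the $Z_\alpha$, so it is uniformly invertible.

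Put $\mathcal L(a)=\int\mathfrak e(U(a))\,d\eta$, and let $\mathcal R(a)$ be its Euler–Lagrange expression. Then
$$\mathcal R=2G^Tc+O(R^{-200}).\tag{3.3}$$

### 3.3. The reduced Lagrangian

**Proposition 3.3.** *Put $\omega_j=\phi_j'-kx_j$. Modulo constants and null Lagrangians,*
$$R^3\mathcal L=\sum_j\Big[-My_j'(x_j''+x_j)+\frac{KR}2\omega_j^2+\omega_jP(a_j)+\sum_{i=4}^{i_1}\varepsilon^{i-3}P_i(a_j)\Big]+R^3W+R^{-\gamma/2}\mathcal L_* .$$
*Here $\mathcal L_*$ is a local functional, and $P,P_i$ are polynomials in $a_j$ and its derivatives. Each monomial contains at most two derivatives in $P$, and at most $i$ in $P_i$.*

*Proof.* **Step 1. Separating the strands.** Let $U_1$ and $\mathcal L_1$ correspond to $N=1$. Products of tails of different strands are $O(R^{-3+\gamma/4})$. Thus $\bigoplus_jU_1(a_j)$ satisfies (3.2) to this accuracy. The iteration above shows that it differs from $U(a)$ by $O(R^{-3+\gamma/4})$.

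The residual of either map is $\prec R^{-\gamma}$, so this difference changes $\mathcal L$ by $O(R^{-3-\gamma/2})$. In the cross terms of $\mathfrak e(\bigoplus U_1)$ we may, with the same error, replace $U_1$ by $U^0$, $\varrho$ by $1$, and $\varepsilon\partial_\theta$ by $0$. Lemma 3.1 gives
$$\mathcal L=\sum_j\mathcal L_1(a_j)+W+O(R^{-3-\gamma/2}).$$

**Step 2. One strand.** Up to $O(R^{-\infty})$, $\mathcal L_1$ is a smooth function of $\varepsilon$, $\varepsilon x$ and the $\varepsilon^ia^{(i)}$ with $i\ge1$. Taylor expansion gives $\mathcal L_1=\sum_{i\le i_1}\varepsilon^iP_i+O(R^{-4})$, with the stated bound on derivatives. To identify $P_i$ for $i\le3$, we may fix a smooth periodic configuration $\tilde a$ and let $\varepsilon\to0$.

Use normal coordinates about the curve $((R+\tilde x)e^{i\theta},\tilde y)$. Obtain a normal frame $(e_1,e_2)$ from the radial and vertical vectors by the minimal rotation. In each normal plane place $\mathsf R_{Q\theta+\tilde\phi}v_{\tilde k}$. Here $\tilde k$ is the twist per unit arclength $s$ relative to a parallel frame:
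$$\tilde k\,ds=(Q+\tilde\phi'-e_1'\cdot e_2)\,d\theta,\qquad \tilde k=k+\varepsilon\tilde\omega+O(\varepsilon^2).$$

Let $\mathbf k$ be the curvature vector. By radial symmetry, the energy of this tube is $\int g(\tilde k)\,ds$ plus terms at least quadratic in $\mathbf k$ and $d\tilde k/ds$. Its residual is linear in $\mathbf k$, up to $O(\varepsilon^2)$.

This linear term has angular mode one, so it is orthogonal to $\mathbf e\times v$. It is also orthogonal to the translations, since its pairing with them is proportional to $(g-kg')\mathbf k=0$. We remove it by a corrector linear in $\mathbf k$. The resulting map $\tilde U$ has residual $O(\varepsilon^2)$.

Every term of its energy per unit length, other than $g(\tilde k)$, has the form
$$\varepsilon^2\,\mathrm{const}+\varepsilon^3(\text{affine in }\tilde x\text{ and derivatives of }\tilde a)+O(\varepsilon^4).$$
An affine expression with constant coefficients is a constant, plus a null Lagrangian, plus a multiple of $\tilde\omega$.

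By Definition 2.1(b), $g(\tilde k)=M\tilde k+\frac K2(\tilde k-k)^2+O(|\tilde k-k|^3)$. Expanding the frame gives
$$\int e_1'\cdot e_2\,d\theta=\varepsilon^2\int\tilde y'(\tilde x''+\tilde x)\,d\theta+O(\varepsilon^3).$$
Hence the energy of $\tilde U$ has the claimed form through order $\varepsilon^3$.

Finally, choose $a=\tilde a+O(\varepsilon)$ so that $\tilde U$ satisfies the first condition in (3.2). Then $\tilde U-U_1(a)=O(\varepsilon^2)$, and the two integrals of $\mathfrak e$ differ by $O(\varepsilon^4)$. The leading part of $a-\tilde a$ is affine in $\tilde x$ and $\tilde a'$. Passing from $\tilde a$ to $a$ therefore changes only $P$. ∎

Introduce new unknowns $\tau_j=KR\omega_j+P(a_j)$. The equation $\mathcal R=0$ is then the critical point equation of the *model functional*
$$\mathcal A(a,\tau)=\int_{\mathcal S}\big[-My'(x''+x)+\tau(\phi'-kx)\big]+R^3\int_0^{2\pi}W\tag{3.4}$$
plus the integrals of $-\varepsilon(\tau-P)^2/2K$, $\varepsilon^{i-3}P_i$ and $R^{-\gamma/2}\mathcal L_*$.

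Let $\mathcal P$ be the gradient of these additional terms. Suppose that $a$ is admissible and that $(a,\tau)$ and its derivatives are $\prec1$. Then $\mathcal P\prec R^{-\gamma/2}$. Counting derivatives gives, with a finite sum,
$$\|d\mathcal P[b,\dot\tau]\|_{L^2\times H^2}\prec R^{-\gamma/2}\sum_i\big\|(R^\gamma\varepsilon\partial_\theta)^i(b,\dot\tau)\big\|_{H^3\times H^1}.\tag{3.5}$$
The same estimate holds in higher Sobolev norms.

## 4. Braided solutions of the reduced system

### 4.1. The planar diagram

Let $N\ge3$, and let $q$ be large. Let $p(t)$ be the $2\pi$-periodic step function which, on each interval $(\pi l/N,\pi(l+1)/N)$, equals the value of $-\cos t$ at the midpoint. Let $X$ be the periodic solution of $(q/N)^2X''+X=p$. Define
$$x^0_j(\theta)=X(t_j),\qquad t_j=(q\theta+2\pi j)/N,\qquad j\in\mathbb Z/N .$$
Then $x^0_j(\theta+2\pi)=x^0_{j+q}(\theta)$, which specifies $\mathcal S$. Also $\sum_jx_j^0=0$, and $x^0$ has mean zero on each component of $\mathcal S$.

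As $q\to\infty$, the rescaled function $X$ tends to a quadratic spline. Its derivative is a positive multiple of the piecewise linear interpolant of $-\sin t$. Thus $X$ is even and strictly decreasing on $(0,\pi)$. Two strands cross exactly when their phases are $\pm\pi l/N$ with $1\le l<N$, and they cross transversally. We call $l$ the *level* of the crossing.

A crossing $c$ determines two points $c^\pm\in\mathcal S$, according to the sign of the phase. Write $\Delta u(c)=u(c^+)-u(c^-)$. The jumps of $x^{0\prime\prime}$ at $c^\pm$ are opposite, so
$$M(x^{0\prime\prime}+x^0)'+\sum_c\lambda_c^0(\delta_{c^+}-\delta_{c^-})=0,\qquad\lambda^0_c\ne0.\tag{4.1}$$
Both $\lambda_c^0$ and $\Delta x^{0\prime}(c)$ are proportional to $\sin(\pi l/N)$. Hence $\lambda_c^0=Mw\,\Delta x^{0\prime}(c)$ with a single constant $w$. The spline limit gives
$$\pi w/q\longrightarrow1-\cos(\pi/N)\qquad(q\to\infty).$$

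A choice of signs $\epsilon_c$ for $\Delta y(c)$ turns the diagram into a closed braid. The next lemma follows Manturov's argument [18].

**Lemma 4.1.** *For every link $\Gamma$ there are $N$, arbitrarily large $q$, and signs $\epsilon_c$ with $\sum_c\epsilon_c\ne0$, for which this closed braid is $\Gamma$.*

*Proof.* By Alexander's theorem [1], $\Gamma$ is the closure of a braid. By conjugation and stabilization, we arrange that each of its $r$ components has $N/r$ strands and that the exponent sum is nonzero.

One period $2\pi/q$ of the diagram permutes the strands by an $N$-cycle. After conjugation, our braid is therefore a braid over $r$ periods followed by a pure braid.

In $N$ periods, each pair of strands crosses twice. Placing the strands at distinct constant heights gives the identity braid. If strands $i,j$ are the top two, switching one of their two crossings gives either Artin generator $A_{ij}^{\pm1}$. These generate the pure braid group. Appending copies of the identity makes $q$ as large as desired. ∎

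### 4.2. The limit problem

Let $\mathcal X=\{\phi':\phi\in H^2(\mathcal S),\ \Delta\phi(c)=0\text{ for all }c\}$, and put
$$\mathcal H(u)=\int_{\mathcal S}(u'^2-u^2)-w\sum_c\Delta u(c)^2 .$$

**Lemma 4.2.** *For large $q$, the null space of $\mathcal H$ on $\mathcal X$ is spanned by $\cos\theta$, $\sin\theta$ and $x^{0\prime}$.*

*Proof.* These three functions are null vectors, by translation invariance and by differentiating (4.1).

The points of $\mathcal S$ with $t\in(\pi/N)\mathbb Z$ form a lattice in the variables $(t,\theta)$. We decompose $u$ into Bloch waves, with characters $e^{i(lt+n\theta)}$. The crossings couple only $(l,n)$ and $(-l,n)$, and we may take $0\le l\le N/2$.

For $l=0$, the function $u$ is the same on all strands and has mean zero. This gives exactly $\cos\theta$ and $\sin\theta$.

For $l\ge1$, rescale the edges to unit length and first let $q\to\infty$. The two waves advance in phase by $2\alpha$ and $2\beta$ per edge, where $\alpha-\beta=\pi l/N$ and $\alpha+\beta=\pi n/q$. Let $u_\pm$ be their amplitudes at the vertices, and $\bar u_\pm$ those of their edge averages. Membership in $\mathcal X$ means that $(\bar u_+,\bar u_-)$ is proportional to $(\sin\alpha,\sin\beta)$.

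The least Dirichlet energy of the first wave on an edge is $4\sin^2\!\alpha\,|u_+|^2+12|\bar u_+-u_+\cos\alpha|^2$. Put $\Sigma=\sin^2\alpha+\sin^2\beta$. Minimizing over the averages, the total energy per edge is
$$4\sin^2\!\alpha\,|u_+|^2+4\sin^2\!\beta\,|u_-|^2+\frac{12}{\Sigma}\,|u_+\cos\alpha\sin\beta-u_-\cos\beta\sin\alpha|^2 .$$
This form is positive definite. The crossing term per edge is $-(1-\cos\frac\pi N)|u_+-u_-|^2$.

Put $\mathsf c=\cos(\pi l/N)$ and $\mathsf d=\sin(\alpha+\beta)\sin(\pi l/N)$, so that $\Sigma=1-\mathsf c\cos(\alpha+\beta)$. Inverting the $2\times2$ form, its minimum under $|u_+-u_-|=1$ is
$$\frac{\Sigma^2(6-2\Sigma)+(6+2\Sigma)\mathsf d^2}{\Sigma^2+3(1-\mathsf c^2)}=1-\mathsf c+\frac{\Sigma^2(5+\mathsf c-2\Sigma)-3(1-\mathsf c)^2(1+\mathsf c)+(6+2\Sigma)\mathsf d^2}{\Sigma^2+3(1-\mathsf c^2)} .$$
On $[1-\mathsf c,1+\mathsf c]$, the function $\Sigma^2(5+\mathsf c-2\Sigma)$ is smallest at the left endpoint, where it equals $3(1-\mathsf c)^2(1+\mathsf c)$.

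So the minimum exceeds $1-\cos\frac\pi N$ unless $l=1$ and $\alpha+\beta\equiv0$ modulo $2\pi$. At that point the difference vanishes to exactly second order in $\alpha+\beta$.

For finite $q$, the corresponding difference is a smooth function of $(\alpha+\beta,q^{-2})$, and it is even in $\alpha+\beta$. For $l=1$ it still vanishes at $\alpha+\beta=0$, because of the null vector $x^{0\prime}$. Hence it remains positive elsewhere when $q$ is large. ∎

Fix such a $q$, and choose $\phi^0$ with $\phi^{0\prime}=kx^0$.

To let the crossings move, choose diffeomorphisms $\Phi_\vartheta$ of $\mathcal S$ which depend smoothly on a small $\vartheta=(\vartheta_c)$, with $\Phi_0=\mathrm{id}$, and which translate a neighbourhood of $c^\pm$ by $\vartheta_c$. Write a configuration as $b\circ\Phi_\vartheta^{-1}$, where the $x$-component of $b$ satisfies $\Delta x(c)=0$. Define
$$\mathcal K=\int_{\mathcal S}\big[-My'(x''+x)+\tau(\phi'-kx)\big]+\sum_c\big[\lambda_c\Delta y+\nu_c\Delta x+\sigma_c(\Delta\phi-\Delta\phi^0)\big](c).$$
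The integral is evaluated on the reparametrized configuration, and the sum on $b$.

The critical point equations of $\mathcal K$ define a smooth map of $b\in H^2$, $\tau\in L^2$ and $(\vartheta,\lambda,\nu,\sigma)$. We place the equations dual to $b$ in $H^{-1}$, and the one dual to $\tau$ in $H^1$. By (4.1), there is a line of critical points
$$x=x^0,\quad y=tx^0,\quad\phi=\phi^0,\quad\lambda=\lambda^0,\quad\nu=-t\lambda^0,\quad\tau=\sigma=\vartheta=0.\tag{4.2}$$

**Lemma 4.3.** *Along (4.2), the linearization is Fredholm of index zero and has an eight-dimensional kernel. Its $(x,\phi)$-components are spanned by*
$$(\cos\theta,k\sin\theta),\quad(\sin\theta,-k\cos\theta),\quad(0,1),\quad(x^{0\prime},\phi^{0\prime}).$$
*At $t=0$, its $y$-components are spanned by $1$, $\cos\theta$, $\sin\theta$ and $x^0$.*

*Proof.* The shear $y\mapsto y+tx$, $\nu\mapsto\nu-t\lambda$ preserves $\mathcal K$, so we may take $t=0$. Since $\mathcal K$ is linear in $(y,\tau,\nu,\sigma)$, its Hessian then consists of an operator $T$ on $(x,\phi,\vartheta,\lambda)$ and the transpose of $T$. The operator $T$ is elliptic of index zero.

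Consider an element of $\ker T$, and let $u$ be the variation of $x$ in the original parameter. Then $u\in\mathcal X$ and $\delta\vartheta_c=-\Delta u(c)/\Delta x^{0\prime}(c)$. Linearizing (4.1) shows that
$$u''+u+w\sum_c\Delta u(c)(\delta_{c^+}-\delta_{c^-})$$
is a step function with opposite jumps at $c^\pm$. Such a function annihilates $\mathcal X$. So $u$ is one of the null vectors in Lemma 4.2.

The function $u$ determines $\delta\vartheta$ and $\delta\lambda$. Since the diagram is connected, it also determines $\delta\phi$ up to one constant. Thus $\dim\ker T=4$, and the transpose has a four-dimensional kernel as well. The listed vectors lie in these kernels. ∎

Seven of these directions come from Euclidean motions and rotations of the target. The eighth is the parameter $t$. To fix it we shall need
$$\kappa_0:=\sum_c\epsilon_c\lambda_c^0\ne0.\tag{4.3}$$

We can arrange this by slightly changing the values of $p$, keeping $p$ even and of mean zero. This varies the $N-1$ values of $\lambda^0_c$, one for each level, independently. Since $\sum\epsilon_c\neq0$, (4.3) holds after such a change. Equation (4.1) and the eight kernel vectors persist. The dimension of the kernel cannot increase, so Lemma 4.3 remains true.

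Let $\ell_1,\dots,\ell_7$ be the integrals over $\mathcal S$ of
$$x\cos\theta,\quad x\sin\theta,\quad\phi,\quad y,\quad y\cos\theta,\quad y\sin\theta,\quad xx^{0\prime}.$$
Let $\ell_8=\int yx^0\big/\int(x^0)^2$. These eight functionals are independent on the kernel.

### 4.3. The model equation

We let $R$ vary in $[R_0,2R_0]$, with $R_0$ large. We freeze $\Lambda$ at its value for $R_0$ and put $A=\exp((\log R_0)^{1/4})$. Every power of $d$ is then $A^{o(1)}$, and $A\prec1$.

**Proposition 4.4.** *There are an admissible $a$, a function $\tau$, and numbers $\rho_i$ such that*
$$\mathcal A'(a,\tau)=\sum_{i=1}^7\rho_i\ell_i+O(R^{-\infty}).$$
*They are $\prec1$, together with all derivatives in $\theta$ and $\log R$. The strands form the closed braid of Lemma 4.1. For every $s\ge0$, the linearized system is solvable with*
$$\|b\|_{H^{s+3}}+\|\dot\tau\|_{H^{s+1}}+|\dot\rho|\prec\Big\|\mathcal A''(b,\dot\tau)-\sum_{i=1}^7\dot\rho_i\ell_i\Big\|_{H^s\times H^{s+2}}+\sum_{i=1}^7|\ell_i(b)| .\tag{4.4}$$

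*Proof.* **Step 1. Rescaling.** Write $a=A\,b\circ\Phi_\vartheta^{-1}$, and rescale $\tau$ by $A$ as well. We work within distance $d^{-2}$ of (4.2), with $|t|\le1$.

Away from their crossings, two strands are at distance $\gtrsim A$. We may therefore cut off $W$ near each crossing, at a cost $O(R^{-\infty})$. The interaction in $A^{-2}\mathcal A$ becomes $A^{-1}\sum_c\operatorname{Re}\zeta_c$, where
$$\zeta_c=e^{iA\Delta\phi(c)}I_c(H_c,b),\qquad H_c=A\Delta y(c),$$
$$I_c(H,b)=\frac{c_0R^3}A\int\chi(s)K_0\Big(\mu\big|(0,H)+A(\Delta z(s)-\Delta z(0))\big|\Big)e^{iA(\Delta\phi(s)-\Delta\phi(0))}\,ds .$$
Here $s$ is the parameter centred at the crossing, and $\chi$ is a fixed cutoff.

For $|H|\asymp d$, only the range $|s|\lesssim d^2/A$ matters. Since $H^2\subset C^{1,1/2}$, the strands can be replaced there by their tangents. We use
$$\int_{\mathbb R}K_0\big(\mu\sqrt{D^2+s^2}\big)\,ds=\frac\pi\mu e^{-\mu D}.$$
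Put $\mathsf v=\Delta z'(0)$. When $\Delta\phi'(0)=0$, we get
$$I_c=\frac{\pi c_0R^3}{\mu A^2|\mathsf v|}\exp\Big(-\mu|H|\frac{|\mathsf v_1|}{|\mathsf v|}\Big)\big(1+O(A^{-1/2+o(1)})\big).\tag{4.5}$$
Throughout our neighbourhood, (4.5) holds with relative error $o(1)$, and so does its derivative in $H$. All derivatives of $\log I_c$ in $(H,b)$ are $A^{o(1)}$.

Moreover, $I_c$ depends on $b$ only through the differences $b(s)-b(0)$. Hence
$$A^{-1}|d_b\log I_c[\dot b]|\le A^{o(1)}\min\big(A^{-1/2}\|\dot b\|_{H^1},\ A^{-1}\|\dot b\|_{H^2}\big),\tag{4.6}$$
and the same holds after further differentiation in $(H,b)$.

**Step 2. A regular perturbation.** Introduce the unknowns
$$\lambda_c=\operatorname{Re}(\zeta_c\,\partial_H\log I_c),\qquad\sigma_c=-\operatorname{Im}\zeta_c .$$
They are the coefficients of $\Delta\dot y(c)$ and $\Delta\dot\phi(c)$ in the variation of the interaction.

Near $(\lambda_c^0,0)$, (4.5) lets us invert these relations with $\operatorname{sign}H_c=\epsilon_c$. This expresses $H_c\asymp\epsilon_cd$, and the phase $A\Delta\phi(c)$ modulo $2\pi$, as functions of $(\lambda_c,\sigma_c,b)$ with derivatives $A^{o(1)}$. The phase is close to $0$ or $\pi$, according to the sign of $\epsilon_c\lambda^0_c$. Choose its branch within $2\pi$ of $A\Delta\phi^0(c)$, and keep this choice for all $R\in[R_0,2R_0]$.

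The critical point equations now become those of $\mathcal K$, perturbed in two ways. The equations for $\Delta y(c)$ and $\Delta\phi(c)-\Delta\phi^0(c)$ acquire right-hand sides $O(A^{-1+o(1)})$. The equations dual to $b$ acquire the sources (4.6).

Prescribe $\ell_1,\dots,\ell_8$ to have their values at (4.2), so that $\ell_8=t$, and add eight Lagrange multipliers. By Lemma 4.3 and the contraction principle, there is a solution within $A^{-1/2+o(1)}$ of (4.2). It is smooth in $(t,\log R)$, with derivatives $A^{o(1)}$.

**Step 3. The parameter $t$.** Let $\mathsf E(t)$ be the value of the rescaled functional at this solution. Then $\mathsf E'(t)$ is the eighth multiplier.

The functional $\mathcal K$ vanishes and is stationary along (4.2). Pair its gradient at our solution with the deviation from (4.2), using the second bound in (4.6). This shows that $\mathcal K=O(A^{-3/2+o(1)})$ at the solution. Therefore
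$$\mathsf E(t)=A^{-1}\sum_c\big(\operatorname{Re}\zeta_c-\lambda_c^0H_c\big)+O(A^{-3/2+o(1)}).$$

At the solution $\Delta\phi'(0)=0$, so (4.5) applies. Up to $O(A^{-1/2+o(1)})$, we have $|\zeta_c|=|\lambda_c^0|\sqrt{1+t^2}/\mu$ and
$$H_c=\epsilon_c\frac{\sqrt{1+t^2}}\mu\log\frac{\pi c_0R^3}{A^2|\lambda_c^0\,\Delta x^{0\prime}(c)|(1+t^2)} .$$
Interpolating the errors with the bounds on higher derivatives gives
$$\frac Ad\,\mathsf E(t)=-\kappa_0\sqrt{1+t^2}+o(1)\quad\text{in }C^2[-\tfrac12,\tfrac12].$$
By (4.3), $\mathsf E$ has a critical point $t=o(1)$ at which $|\mathsf E''|\gtrsim d/A$. There the eighth multiplier vanishes. The linearized system with only seven constraints has an inverse of norm $\prec1$.

**Step 4. Conclusion.** The distance between strands is at least $(1-o(1))d$, so $R^3W$ and its derivatives are $\prec1$. The differential equations of (3.4) then bound every derivative of $(a,\tau)$ by $\prec1$. In particular, $a$ is admissible.

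Since the solution is smooth, undoing the reparametrization in the linearized system costs only factors $\prec1$. This gives (4.4) with $\|b\|_{H^1}+\|\dot\tau\|_{L^2}$ on the left. The linearized differential equations give the higher norms. The signs of the $H_c$ determine the braid. ∎

### 4.4. The approximate solution

**Proposition 4.5.** *There is a configuration $a$, within $O(R^{-\gamma/3})$ of the one above and with the same bounds, such that $c(a)$ and $\mathcal F(U(a))$ are $O(R^{-100})$. Estimate (4.4) holds at $a$.*

*Proof.* Solve $\mathcal A'+\mathcal P=\sum\rho_i\ell_i$ by iteration, using the fixed inverse (4.4). Each step loses finitely many derivatives and gains $R^{-\gamma/2+o(1)}$, by (3.5). After finitely many steps,
$$R^3\mathcal R(a)=\sum_{i=1}^7\rho_i\ell_i+O(R^{-150}).$$

Let $J_1,\dots,J_7$ be the variations of $U(a)$ generated by the three translations, the three spatial rotations and the target rotation. We divide the two tilts by $R$. We add a target rotation to the rotation about the axis, so that it acts by $\partial_\theta$.

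Define $b_j$ by $Gb_j=\langle J_j,Z\rangle$. Up to $O(R^{-\gamma/2})$, the $b_j$ are $a'$ and the six explicit trigonometric vectors of Lemma 4.3. Hence the matrix $(\ell_i(b_j))$ has an inverse $\prec1$.

Invariance of the energy gives $\int\langle\mathcal F(U),J_j\rangle\,d\theta=O(R^{-\infty})$. By (3.2) and (3.3), it follows that $\rho=O(R^{-140})$. The same two identities give the result. ∎

## 5. The exact solution

Put $U=U(a)$. Since the derivatives of $a$ are $\prec1$, the iteration of Proposition 3.2 gives $U-U^0(a)\prec\varepsilon$. We cut $U$ off to $\mathbf e$ for $|\eta|\ge\Lambda/2$, with error $O(R^{-\infty})$.

Let $\mathbf L$ be the linearized operator on $\mathbb R^2\times\mathbb S^1$. We extend it to $\mathbb C^3$-valued functions by letting it act on the normal component as $(1-P_U)(1-\Delta_\eta-\varepsilon^2\partial_\theta^2)(1-P_U)$. With $D=-i\varepsilon\partial_\theta$, it has the form
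$$\mathbf L=D\mathbf L_2D+D\mathbf L_1+\mathbf L_1^*D+\mathbf L_0 .$$
The $\mathbf L_i$ act in $\eta$, and their $\theta$-derivatives are $\prec1$. Norms without subscripts are those of $L^2(d\eta\,d\theta)$.

### 5.1. Localization in frequency

Let $\mathbf L_\theta(\xi)$ be obtained by freezing $\theta$ and replacing $D$ by $\xi$. Away from the strands it is bounded below, uniformly in $\xi$.

Apply Agmon's estimate, and cut off a function $\varphi$ between distances $d/4$ and $d/3$ from each strand. This gives $\varphi=\varphi_0+\sum_j\varphi_j$ with
$$\|\varphi_0\|_{L^2}+\sum_j\|L^{(j)}(\xi)\varphi_j\|_{L^2}\lesssim\|\mathbf L_\theta(\xi)\varphi\|_{L^2}+R^{-c_1}\|\varphi\|_{H^2}\tag{5.1}$$
for bounded $\xi$. Here $L^{(j)}$ is the translated and rotated copy of $L$, and $c_1\in(0,1)$ is independent of $\gamma$.

We now choose $\gamma<c_1/(100C_0)$, where $C_0\ge1$ is as in (2.4). Then $\mathbf L_\theta(\xi)$ has an inverse of norm $\lesssim R^{C_0\gamma}$ whenever $\operatorname{dist}(\xi,\Xi)\ge R^{-\gamma}/10$. For large $\xi$, this follows from Gårding's inequality.

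Let $\chi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $h_\xi=\chi(R^\gamma(D-\xi))h$.

**Lemma 5.1.** *If $\|h\|\le1$ and $\|\mathbf Lh\|\lesssim R^{-10}$, then*
$$\Big\|h-\sum_{\xi\in\Xi}h_\xi\Big\|+\sum_{\xi\in\Xi}\|\mathbf Lh_\xi\|\lesssim R^{-8}.$$

*Proof.* Use the semiclassical parametrix for operator-valued symbols [21, App. A], on the region where $\mathbf L_\theta(\xi)$ is invertible. Each derivative of the inverse symbol costs at most $R^{C_0\gamma+o(1)}$. Successive terms therefore gain $R^{-1+2C_0\gamma+o(1)}$.

It follows that the part of $h$ with frequencies in that region is $O(R^{-9})$, together with its second derivatives. Up to $O(R^{-\infty})$, the commutators of $\mathbf L$ with the cutoffs involve only those frequencies. ∎

### 5.2. Nonzero wave numbers

Let $\xi\in\Xi\setminus\{0\}$. Call $Q$ *$\xi$-resonant* if there is a function $u$ whose frequencies satisfy $|D-\xi|\le2R^{-\gamma}$, with $\|u\|=1$ and $\|\mathbf Lu\|\le R^{-7}$.

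**Lemma 5.2.** *Fix $J_0$. Among $J_0$ consecutive sufficiently large integers, at most $N\dim\ker L(\xi)$ are $\xi$-resonant.*

*Proof.* For each resonant $Q$, put
$$u_Q=e^{-i\xi R\theta}u,\qquad T_Q=e^{-i\xi R\theta}\mathbf Le^{i\xi R\theta}.$$
The function $u_Q$ has Floquet multiplier $e^{-2\pi i\xi Q/k}$, and $Du_Q=O(R^{-\gamma})$. By (5.1), $u_Q$ is within $O(R^{-\gamma/2})$, in $L^2_\theta H^2_\eta$, of $\bigoplus_j\ker L^{(j)}(\xi)$.

We claim that, for two of these integers,
$$\int_0^{2\pi}\big|\langle u_Q,(T_Q-T_{Q'})u_{Q'}\rangle\big|\,d\theta=o(\varepsilon).\tag{5.2}$$
The change of $\varrho$ is $\prec\varepsilon^2$. The change of $\varepsilon$ in $D$ contributes $\prec\varepsilon R^{-\gamma}$. The change of $U$ is $\sum_\alpha Z_\alpha\,\delta a_\alpha$, with $\delta a\prec\varepsilon$, up to an error $\prec\varepsilon R^{-\gamma}$.

The term $\sum Z_\alpha\delta a_\alpha$ translates and rotates each string. To first order it changes $L^{(j)}(\xi)$ by a commutator with $L^{(j)}(\xi)$. Such a commutator vanishes between kernel elements. This proves (5.2).

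Put $B=\mathbf L_2(D+\xi)+\mathbf L_1$, with coefficients taken at $Q$. The Wronskian
$$w_{QQ'}(\theta)=\langle Bu_Q,u_{Q'}\rangle+\langle u_Q,Bu_{Q'}\rangle$$
satisfies
$$Dw_{QQ'}=\langle T_Qu_Q,u_{Q'}\rangle-\langle u_Q,T_Qu_{Q'}\rangle .$$
By (5.2), $w_{QQ'}$ is constant on $[0,2\pi]$ up to $o(1)$.

Over one period it is multiplied by $e^{-2\pi i\xi(Q-Q')/k}$. Since $\xi/k$ is irrational and $|Q-Q'|\le J_0$, we get $w_{QQ'}=o(1)$ for $Q\ne Q'$.

On the other hand, $w_{QQ'}$ agrees up to $o(1)$ in $L^1_\theta$ with the form $\bigoplus_jL^{(j)\prime}(\xi)$, evaluated on the kernel components of $u_Q$ and $u_{Q'}$. By (S), this form is definite. In particular, $|w_{QQ}|\asymp1$.

Choose $\theta$ at which all the errors are $o(1)$. The kernel components at this $\theta$ have size $\asymp1$ and are almost orthogonal for a definite form. They are therefore linearly independent in a space of dimension $N\dim\ker L(\xi)$. ∎

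Take $J_0>N\sum_{\xi\in\Xi\setminus\{0\}}\dim\ker L(\xi)$. Any $J_0$ consecutive large integers then contain a $Q$ that is not resonant for any $\xi$. We fix such a $Q$.

### 5.3. The linear estimate

**Proposition 5.3.** *The linearized operator at $\mathsf R_{Q\theta}U$ on $\mathbb R^3$ has a spectral subspace of dimension at most seven for the interval $[-R^{-10},R^{-10}]$.*

*Proof.* Let $h$ belong to this subspace. For $|\eta|\ge\Lambda/2$, the operator is $-\Delta+m^2$. By Agmon's estimate, we may cut $h$ off inside $|\eta|\le\Lambda$ and transfer it to $\mathbb R^2\times\mathbb S^1$. After normalization, $\|h\|=1$ and $\|\mathbf Lh\|\lesssim R^{-10}$.

By Lemma 5.1 and the choice of $Q$, we have $\|h_\xi\|\lesssim R^{-1}$ for $\xi\ne0$. Hence $\|h_0\|=1+o(1)$. The normal component of $h_0$ is $O(R^{-8})$.

Define $b$ by $Gb=\langle h_0,Z\rangle$, and put $h^\perp=h_0-dU[b]$. Then $\langle h^\perp,Z_\alpha\rangle=0$ for every $\theta$. Up to $O(R^{-\infty})$, both $b$ and $h^\perp$ have frequencies $|D|\le3R^{-\gamma}$.

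Differentiating (3.2) and using Proposition 4.5 gives
$$\mathbf L\,dU[b]=\sum_\alpha dc_\alpha[b]\,P_UZ_\alpha+O(R^{-50}).$$
Pair $\mathbf Lh_0$ with $h^\perp$. The two-dimensional Hessian is coercive on the complement of the $Z_\alpha$, and $D$ is small on $h^\perp$. Thus $h^\perp=O(R^{-8})$.

Pairing instead with the $Z_\alpha$ gives $dc[b]\prec R^{-8}$. By (3.3), $\|R^3d\mathcal R[b]\|_{L^2}\prec R^{-5}$.

Put $\dot\tau=KR\,d\omega[b]+dP[b]$. Then $(\mathcal A''+d\mathcal P)(b,\dot\tau)\prec R^{-5}$. At these frequencies, (3.5) can be absorbed into (4.4). We obtain
$$\|b\|_{H^3}\prec R^{-5}+\sum_{i=1}^7|\ell_i(b)| .$$

The map $h\mapsto b$ is linear. If the subspace had dimension at least eight, we could choose $h$ with every $\ell_i(b)=0$. This would give $\|h_0\|=o(1)$, a contradiction. ∎

### 5.4. Proof of Theorem 1.1

The sets $\mathcal U$ and $\mathcal G$ have the required properties, by Lemma 2.2 and Proposition 2.4.

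Put $\mathbf n_0=\mathsf R_{Q\theta}U$. Its derivatives on $\mathbb R^3$ are bounded uniformly in $Q$, and its residual is $O(R^{-99})$ in $H^2(\mathbb R^3)$.

The seven symmetry variations $J_i$ of $\mathbf n_0$ have compact support, and their Gram matrix has an inverse $\prec1$. The linearized operator maps them to $O(R^{-90})$. By Proposition 5.3 and the spectral theorem, its compression to their orthogonal complement is invertible. Elliptic regularity bounds the inverse from $H^2$ to $H^4$ by $CR^{10}$.

Write $\mathbf n=h+\sqrt{1-|h|^2}\,\mathbf n_0$, with $h$ tangent to $\mathbf n_0$ and orthogonal to the $J_i$. The nonlinear remainder is uniformly quadratic from $H^4(\mathbb R^3)$ to $H^2(\mathbb R^3)$. The contraction principle gives $\|h\|_{H^4}\lesssim R^{-89}$ such that the gradient of $E$ at $\mathbf n$ equals $\sum_i\rho_iP_{\mathbf n}J_i$.

This gradient is orthogonal to the seven symmetry variations of $\mathbf n$, by invariance of $E$. On the support of the $J_i$, these variations differ from the $J_i$ by $O(R^{-80})$. Hence every $\rho_i$ vanishes, and $\mathbf n$ is an exact solution. It is smooth by elliptic regularity. It converges exponentially to $\mathbf e$ because $m>0$.

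The map $U^0(a)$ takes the value $-\mathbf e$ exactly on the strands, and it does so uniformly transversally. The map $\mathsf R_{-Q\theta}\mathbf n$ is $C^1$-close to $U^0(a)$ in $\eta$, uniformly in $\theta$. Thus $-\mathbf e$ is a regular value, and $\mathbf n^{-1}(-\mathbf e)$ is a closed braid isotopic to the strands. By Lemma 4.1 it has the link type $\Gamma$.

Finally, the preimage of a nearby value turns $Q$ times around each strand in one circuit, because $\phi$ is single-valued on $\mathcal S$. Its linking number with the position curve is $\pm NQ$ plus the signed crossing number of the fixed diagram. The Hopf invariant therefore has modulus $NQ+O(1)$, and letting $Q\to\infty$ gives infinitely many solutions. ∎

**Remark 5.4.** The proof applies to any potential that has a string satisfying (S). For $V_m$ the string exists by Lemma 2.2, so only (S) remains to be checked. It is a condition on finitely many $2\times2$ systems of ordinary differential equations. Inner variations and finite-dimensional reduction are used here in their standard forms; see [3] for a recent gluing construction for time-dependent vortex filaments.
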